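\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem*{prop}{Proposition}
\newtheorem*{thm}{Theorem}
\newtheorem*{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\newtheorem*{defi}{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\git}{/\!\!/}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tr}{Tr}

\title[Simplicity of differential operators on self-dual quotients]{Simplicity of differential operators on self-dual quotients and on graph connections}
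\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the algebra of differential operators on $W\git H$ is simple for every self-dual representation $W$ of a complex reductive group $H$. This answers a question of Levasseur and Stafford for all orthogonal and all symplectic representations, and for all representations of connected semisimple groups whose Weyl group contains $-1$. Along the way we prove a conjecture of Benoist and Kobayashi on the weights of orthogonal representations.

It follows that the differential operators on a moduli space of graph connections form a simple algebra, whatever the graph, the compact structure group and the gauge group. For the full gauge group we determine exactly which spins give a simple algebra of quantum observables.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{}\label{1-1}
Let $G$ be a connected compact Lie group and $\Gamma=(V,E,s,t)$ a finite connected oriented graph. Subgroups $K_v\subseteq G$ determine a gauge group $\mathbf{K}=\prod_{v\in V}K_v$, acting on the space $G^E$ of graph connections by $g_e\mapsto k_{s(e)}g_ek_{t(e)}^{-1}$.

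Reshetikhin and Stokman \cite{RS} attach a quantum spin system to each finite dimensional $\mathbf{K}$-representation $S$. Its states are the equivariant representative functions,
\[
\cH=\bigl(\mathcal{R}(G^E)\otimes S\bigr)^{\mathbf{K}}.
\]
Its algebra $A_{\Gamma,G,S}$ of {\it quantum observables} is the image in $\End(\cH)$ of the gauge invariant algebraic differential operators on $G^E$. They prove under mild hypotheses that the system is superintegrable.

\subsection{}\label{1-2}
Here we study the observables themselves. If the complexified gauge action were free, they would be the differential operators on a smooth affine variety, possibly with coefficients in a vector bundle, and such an algebra is simple. In general the action is not free, and the complexified moduli space
\[
X_{\Gamma,G,\mathbf{K}}:=\Spec\,\mathcal{R}(G^E)^{\mathbf{K}}
\]
is singular. A proper quotient of the algebra of observables describes a quantum system that is confined to a proper closed subset of the moduli space. Simplicity thus says that no singular stratum survives quantisation as a system of its own.

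For trivial $S$ there are two algebras to consider, $A_{\Gamma,G,\C}$ and the larger intrinsic algebra $\cD(X_{\Gamma,G,\mathbf{K}})$ of all differential operators on the moduli space.

\subsection{}\label{1-3}
\'Etale locally the moduli space is the quotient $W\git H$ of a representation $W$ of a reductive group $H$. Levasseur and Stafford \cite{LS1} asked in 1989 whether $\cD(W\git H)$ is simple. The question is stated as Conjecture 1.1 in \cite{SV}.

Affirmative answers were obtained for finite groups by Kantor \cite{Ka}, for the classical rings of invariants by Levasseur and Stafford \cite{LS1}, for tori by Musson and Van den Bergh \cite{MV}, and for certain representations of $\mathrm{SL}_2$ by Van den Bergh \cite{VdB}. Smith and Van den Bergh \cite{SV} treat linearly reductive groups in positive characteristic. The algebra of radial parts of invariant operators has been determined for adjoint representations \cite{Wa,LS2} and studied for polar representations \cite{BLNS}. Schwarz \cite{Sc2} compares it with $\cD(W\git H)$.

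\subsection{}\label{1-4}
Our main theorem makes no assumption on the size of the representation, on its stabilisers, or on the group.
\begin{thm}
Let $H$ be a complex reductive group and $W$ a finite dimensional representation of $H$ with $W\simeq W^*$. Then $\cD(W\git H)$ is a simple algebra.
\end{thm}
The theorem covers the orbit spaces of all real representations of compact Lie groups, for instance the invariants of tuples of matrices under simultaneous conjugation. It also covers {\it every} representation of a connected semisimple group whose simple factors are of type $A_1$, $B_n$, $C_n$, $D_{2n}$, $E_7$, $E_8$, $F_4$ or $G_2$. We make no claim about representations that are not self-dual.

\subsection{}\label{1-5}
The local models of moduli spaces of graph connections are always self-dual.
\begin{cor}
The algebra $\cD(X_{\Gamma,G,\mathbf{K}})$ is simple for all $\Gamma$, $G$ and $\mathbf{K}$.
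\end{cor}

\subsection{}\label{1-6}
In the presence of spin there is a sharp threshold. Let $G$ be semisimple, with simple roots $\alpha_i$ and half sum of positive roots $\varrho$. Take $\mathbf{K}=G^V$, and let $S=\bigotimes_vS_v$ be irreducible, with $S_v$ of highest weight $\lambda_v$. Assume that $\lambda:=\sum_v\lambda_v$ lies in the root lattice, since otherwise $\cH=0$.
\begin{thm}
Suppose that $r:=\#E-\#V+1\geq 2$. Then $A_{\Gamma,G,S}$ is simple if and only if
\[
2(r-1)\varrho-\lambda\in\sum_i\mathbb{Z}_{>0}\,\alpha_i.
\]
\end{thm}
For $G=\mathrm{SU}(2)$ the condition says that the spins at the vertices add up to less than $r-1$.

\subsection{}\label{1-7}
For a representation $U$ of $H$ and a real cocharacter $\beta$, write $\rho_U(\beta)$ for half the sum of the absolute values of the eigenvalues of $\beta$ on $U$. The step that frees Theorem \ref{1-4} of all hypotheses is a descent argument for the function $\rho_W-\rho_{\fh}$. The same argument gives the following result.
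\begin{thm}
Let $W$ be an orthogonal representation of $H$. If the points with abelian stabiliser in $\fh$ are dense in $W$, then $\rho_{\fh}\leq\rho_W$.
\end{thm}
This was conjectured by Benoist and Kobayashi \cite[Conj.~2.10 and 2.13]{BK2}. They verified it case by case when $\fh$ is simple, and when $W=\fg/\fh$ for a semisimple Lie algebra $\fg\supseteq\fh$. The latter case is the hard part of their classification of tempered reductive homogeneous spaces, for which they asked for a uniform proof \cite[\S1.5]{BK2}. Our proof of Theorem \ref{1-7} uses no classification.

\subsection{}\label{1-8}
Several of our tools come from earlier work. The convexity of $\rho_U$, and the use of a slice at a generic point, occur in \cite{BK1,BK2}. Positivity of $\rho_W-\rho_{\fh}$ is the condition on monopole charges of Gaiotto and Witten \cite{GW}. The estimate in \S\ref{4-5} is a version with spin of the vanishing theorem of McGerty and Nevins \cite{MN}, of which we give a direct proof. The idea of detecting an ideal by a finite dimensional module over a quantised slice is due to Losev, see \cite{Lo,BL}. Classification enters once, in \S\ref{3-8}, where we quote the tables of \cite{AVE,Sc1}.

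\subsection{}\label{1-9}
The sections are arranged as follows.

In {\it Section \ref{2}} we introduce the algebras of invariant differential operators and show that their simplicity is a local question.

In {\it Section \ref{3}} we carry out the descent. We prove Theorem \ref{1-7} and the strict inequality that is needed for the main theorem (Proposition \ref{3-7}).

In {\it Section \ref{4}} we show that the strict inequality rules out finite dimensional modules over quantum Hamiltonian reductions.

In {\it Section \ref{5}} we pass from finite dimensional modules to arbitrary ideals, and prove Theorem \ref{1-4}.

In {\it Section \ref{6}} we return to graph connections, and prove Corollary \ref{1-5} and Theorem \ref{1-6}.

\vspace{.5cm}
\noindent
{\bf Conventions:} Varieties and algebras are defined over $\C$. Reductive groups may be disconnected, and $H^0$ is the identity component of $H$. Their representations are finite dimensional and algebraic. Weights are counted with multiplicity. Ideals are two-sided unless we say otherwise. We write $Z\git H=\Spec\C[Z]^H$.

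\section{Invariant differential operators}\label{2}
This section fixes the algebras that we work with and reduces their simplicity to the case of a linear action.

\subsection{}\label{2-1}
Let $R$ be a commutative domain and $R\rightarrow B$ a homomorphism of algebras. We say that $B$ is {\it simple over $R$} if $BfB=B$ for all nonzero $f\in R$.

Let $X$ be an irreducible affine variety and $\cD(X)$ the algebra of differential operators on $\C[X]$ in the sense of Grothendieck. Taking repeated commutators with functions shows that each nonzero ideal of $\cD(X)$ contains a nonzero function. Hence $\cD(X)$ is simple as soon as some subalgebra containing $\C[X]$ is simple over $\C[X]$.

\subsection{}\label{2-2}
Finite quotients cause no difficulty.
\begin{lem}
Let a finite group $\Pi$ act on $X$. If $\cD(X)$ is simple, then so is $\cD(X/\Pi)$.
\end{lem}
\begin{proof}
We may assume that the action is faithful. The order of differential operators is additive, so the units of $\cD(X)$ are functions and inner automorphisms fix $\C[X]$. Thus $\Pi$ acts by outer automorphisms, and $\cD(X)^\Pi$ is simple by \cite[Cor.~2.6]{Mo}. Now apply \S\ref{2-1} to its image in $\cD(X/\Pi)$.
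\end{proof}

\subsection{}\label{2-3}
Let a reductive group $H$ act on a smooth affine variety $Z$ with irreducible quotient, and let $\sigma:H\rightarrow\mathrm{GL}(S)$ be a representation. Denote by $\tau:\fh\rightarrow\cD(Z)$ the derivative of the action on functions. Put
\[
\cD_S:=\cD(Z)\otimes\End(S),\qquad \widetilde{\xi}:=\tau(\xi)\otimes1+1\otimes\sigma(\xi)\qquad(\xi\in\fh).
\]
The Reynolds operator kills the commutators $[\widetilde{\xi},a]$, so $(\cD_S\widetilde{\fh})^H=(\widetilde{\fh}\cD_S)^H$. The {\it quantum Hamiltonian reduction} is the algebra
\[
\cA(H,Z,S):=\cD_S^H/(\cD_S\widetilde{\fh})^H.
\]
It acts by differential operators on the $\C[Z]^H$-module $(\C[Z]\otimes S)^H$ of covariants. We write $A(H,Z,S)$ for the resulting algebra of operators. Note that
\[
\C[Z]^H\subseteq A(H,Z,\C)\subseteq\cD(Z\git H).
\]

To a cyclic $\cA(H,Z,S)$-module $F=\cD_S^H/I$ we attach the $H$-equivariant $\cD_S$-module
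\begin{equation}\label{MF}
M(F):=\cD_S/(\cD_SI+\cD_S\widetilde{\fh}).
\end{equation}
The Reynolds operator shows that $M(F)^H=F$. The derivative of the $H$-action on $M(F)$ is left multiplication by $\widetilde{\xi}$.

\subsection{}\label{2-4}
Let $Hz\subseteq Z$ be a closed orbit. The stabiliser $L=H_z$ is reductive, and the {\it slice representation} $W_z$ of $L$ is defined by
\begin{equation}\label{slice}
T_zZ\simeq W_z\oplus\fh/\fl.
\end{equation}
By Luna's slice theorem \cite{Lu1} there is a smooth affine $L$-stable subvariety $\Sigma\ni z$ of $Z$ with strongly \'etale maps $H\times^L\Sigma\rightarrow Z$ and $\Sigma\rightarrow W_z$, the latter sending $z$ to $0$. Here {\it strongly \'etale} means obtained by base change from an \'etale map between the quotients.

A representation is self-dual if and only if dual irreducibles occur in it with equal multiplicities. It is orthogonal if and only if in addition the symplectic irreducibles occur with even multiplicities. Since $\fh$ and $\fl$ are orthogonal $L$-modules, so is $\fh/\fl$, and both properties pass from $T_zZ$ to $W_z$.

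\subsection{}\label{2-5}
The following local criterion is of a standard kind, cf. \cite{Sc2}.
\begin{prop}
The algebra $A(H,Z,S)$ is simple over $\C[Z]^H$ if and only if $A(H_z,W_z,S)$ is simple over $\C[W_z]^{H_z}$ for all closed orbits $Hz$. Likewise, $\cD(Z\git H)$ is simple if and only if all $\cD(W_z\git H_z)$ are simple.
\end{prop}
\begin{proof}
Fix $z$, $L$ and $\Sigma$ as in \S\ref{2-4}, with $\Sigma\git L$ irreducible. Let $R$, $R'$, $R_1$ be the algebras of invariant functions for $(H,Z)$, $(L,\Sigma)$, $(L,W_z)$. Let $B$, $B'$, $B_1$ be the corresponding algebras of operators, of either of the two kinds.

The $H$-invariant operators on $H\times^L\Sigma$ are those induced by $(U(\fh)\otimes\cD(\Sigma)\otimes\End(S))^L$, and $U(\fh)$ acts on covariants through $\End(S)$. So $B'$ is also the algebra attached to $(H,H\times^L\Sigma)$. Differential operators and invariants commute with \'etale base change, hence
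\[
B'=R'\otimes_RB=R'\otimes_{R_1}B_1.
\]

Let $\fa\subseteq B$ be an ideal. For $a\in B$ and $g\in R'$ we can write $ag=\sum_ig_iar_i$ with $g_i\in R'$ and $r_i\in R$. Indeed, $R'\otimes R$ surjects onto the functions on each infinitesimal neighbourhood of the diagonal of $\Spec R'$. Hence $R'\fa$ is an ideal of $B'$, with quotient $R'\otimes_R(B/\fa)$.

Suppose that $B_1$ is simple over $R_1$ and that $\fa$ contains a nonzero $f\in R$. The domain $R'$ is algebraic over $R_1$, so $fR'\cap R_1\neq0$. Therefore $R'\fa=B'$, and the left $R$-module $B/\fa$ vanishes after localisation at the image of $z$. If this holds for all closed orbits, then $\fa=B$.

Conversely, suppose that $B$ is simple over $R$, and let $\fa_1\subseteq B_1$ be an ideal containing a nonzero element of $R_1$. The same argument shows that $\fa_1$ contains a function which does not vanish at $0$. The functions in $\fa_1$ form a homogeneous ideal of $R_1$, because $B_1$ contains the Euler vector field. Hence $1\in\fa_1$.
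\end{proof}

\section{Weights of self-dual representations}\label{3}
Throughout this section $W$ is a self-dual representation of a reductive group $H$. We compare its weights with the roots of $H$ by descending to groups of rank one.

\subsection{}\label{3-1}
Let $T\subseteq H$ be a maximal torus and $\ft_{\mathbb{R}}$ the real span of its cocharacters. For $\beta\in\ft_{\mathbb{R}}$ put
\[
\Delta(\beta):=\rho_W(\beta)-\rho_{\fh}(\beta),\qquad Q(\beta):=\Tr_W(\beta^2)-\Tr_{\fh}(\beta^2).
\]
Both are defined in terms of eigenvalues, so they make sense on any torus of $H$.

Let $Hv\subseteq W$ be a closed orbit. By \eqref{slice}, the functions $\Delta$ and $Q$ of the pair $(H_v,W_v)$ are the restrictions of those of $(H,W)$. Suppose that the points whose stabiliser in $\fh$ is abelian (resp. zero) are dense in $W$. Then the same holds for $(H_v,W_v)$, since equivariant \'etale maps are open and preserve the Lie algebras of stabilisers.

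An {\it iterated slice} of $(H,W)$ is a pair obtained from it by passing to a slice representation finitely many times.

\subsection{}\label{3-2}
A {\it wall} is the kernel $\pi\subset\ft_{\mathbb{R}}$ of a nonzero weight of $W\oplus\fh$. Let $T_\pi\subset T$ be the corresponding subtorus of codimension one. The group
\[
C_\pi:=Z_{H^0}(T_\pi)/T_\pi
\]
is isomorphic to $\C^\times$, $\mathrm{SL}_2$ or $\mathrm{PGL}_2$. Let $W_\pi$ be the sum of the nontrivial irreducible $C_\pi$-submodules of $W^{T_\pi}$. Grouping weights according to their kernels gives
\[
\Delta=\sum_\pi\Delta_\pi,\qquad Q=\sum_\pi Q_\pi,
\]
where $\Delta_\pi$ and $Q_\pi$ are the functions of the pair $(C_\pi,W_\pi)$, pulled back along $\ft_{\mathbb{R}}\rightarrow\ft_{\mathbb{R}}/\pi$.

If $C_\pi=\C^\times$, then $\Delta_\pi>0$ away from $\pi$. Otherwise the values at the coroot are as follows, with $R_k$ the module of binary forms of degree $k$:
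\begin{equation}\label{table}
\begin{array}{c|ccccc}
W_\pi&0&R_1&R_1\oplus R_1&R_2&\text{all others}\\ \hline
\Delta_\pi&-2&-1&0&0&>0\\
Q_\pi&-8&-6&-4&0&
\end{array}
\end{equation}
We call $\pi$ {\it passive} in the first two cases of the table. All other walls, including those with $C_\pi=\C^\times$, are {\it active}. Thus $\Delta_\pi\geq0$ for an active wall. For a passive wall, $\Delta_\pi$ is a negative multiple of the absolute value of a root.

\subsection{}\label{3-3}
Active walls produce slices.
\begin{lem}
If $\pi$ is active, then there is a closed orbit $Hv\subseteq W$ with $T_\pi\subseteq H_v$ and $\dim H_v<\dim H$.
\end{lem}
\begin{proof}
The $C_\pi$-module $W_\pi$ has a nonconstant invariant polynomial. For $C_\pi=\C^\times$ take the product of two coordinates of opposite weights, which exist by self-duality. In the remaining cases take a discriminant or a resultant. Hence some nonzero $v\in W_\pi$ has a closed $C_\pi$-orbit.

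By Luna's criterion \cite{Lu2}, a $T_\pi$-fixed point has a closed $H$-orbit if its $Z_H(T_\pi)$-orbit is closed. So $Hv$ is closed. Finally, $v$ is not fixed by $C_\pi$, hence not by $H^0$.
\end{proof}

\subsection{}\label{3-4}
We consider two ways in which $\Delta$ can fail to be positive:
\begin{enumerate}
\item[(a)] $\Delta(\beta)<0$ for some $\beta$,
\item[(b)] $\Delta(\beta)\leq0$ for some $\beta\neq0$.
\end{enumerate}
\begin{lem}
Suppose that $\dim T\geq2$ and that there is an active wall. If \textup{(a)}, resp. \textup{(b)}, holds, then it holds for some $\beta$ lying on an active wall.
\end{lem}
\begin{proof}
Suppose first that $\pi$ is the only active wall. Then $\Delta\leq0$ on $\pi\neq\{0\}$, which settles (b). In case (a) there must be a passive wall $\pi'$, and $\Delta<0$ on $\pi\setminus\pi'$.

Suppose next that there are two distinct active walls $\ker\ell_1$ and $\ker\ell_2$. We may assume that the given $\beta$ lies on no active wall, and that $\ell_1(\beta),\ell_2(\beta)>0$. Choose $\beta'$ with $\ell_1(\beta')>0>\ell_2(\beta')$. The line $\beta+\mathbb{R}\beta'$ misses the origin, and meets an active wall on either side of $\beta$. Let $\beta_-$ and $\beta_+$ be the nearest such points.

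On the segment $[\beta_-,\beta_+]$ the terms $\Delta_\pi$ are linear for active $\pi$ and concave for passive $\pi$. So $\Delta$ is concave there, and $\min\{\Delta(\beta_-),\Delta(\beta_+)\}\leq\Delta(\beta)$.
\end{proof}

\subsection{}\label{3-5}
We now combine the two lemmas.
\begin{cor}
If $(H,W)$ satisfies \ref{3-4}\textup{(a)}, resp. \ref{3-4}\textup{(b)}, then so does an iterated slice which has rank one or has no active walls.
\end{cor}
\begin{proof}
If $(H,W)$ is not already of this form, move $\beta$ to an active wall $\pi$ by Lemma \ref{3-4}, and choose $v$ as in Lemma \ref{3-3}. Then $\beta$ is a real cocharacter of $H_v$, and $\Delta(\beta)$ has the same value for $(H_v,W_v)$ as for $(H,W)$. The representation $W_v$ is self-dual, so we may use induction on $\dim H$.
\end{proof}

\subsection{}\label{3-6}
The conjecture of Benoist and Kobayashi follows.
\begin{proof}[Proof of Theorem \ref{1-7}]
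Suppose that $\Delta$ takes a negative value, and let $(L,W')$ be an iterated slice as in Corollary \ref{3-5}. It has a passive wall, so $\fl$ is not abelian. It has no active wall, because in rank one there is at most one wall.

The module $W'$ is orthogonal by \S\ref{2-4}, hence so is each $W'_\pi$. This excludes $W'_\pi=R_1$. So $W'$ has no nonzero weights, and every point of $W'$ has stabiliser $\fl$. By \S\ref{3-1} some point has an abelian stabiliser, a contradiction.
\end{proof}

\subsection{}\label{3-7}
For the main theorem we need a strict inequality.
\begin{prop}
Suppose that some point of $W$ has a finite stabiliser and that $Q\geq0$. Then $\Delta(\beta)>0$ for all $\beta\neq0$.
\end{prop}
\begin{proof}
The points with finite stabiliser form a dense open subset of $W$. If the conclusion fails, let $(L,W')$ be an iterated slice as in Corollary \ref{3-5} that satisfies \ref{3-4}(b). It has positive rank. By \S\ref{3-1} it satisfies $Q\geq0$ and has points with finite stabiliser.

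Suppose that it has no active walls. By \eqref{table} and $Q\geq0$ it has no passive walls either. Then $L^0$ acts trivially on $W'$, which is impossible.

So $L$ has rank one, its wall $\pi$ is active, and $\Delta_\pi=0$. By \eqref{table}, $W'_\pi$ is $R_1\oplus R_1$ or $R_2$. The first case violates $Q\geq0$. In the second case all stabilisers are infinite.
\end{proof}

\subsection{}\label{3-8}
The {\it index} of a representation of a simple Lie algebra is the ratio of its trace form to the Killing form. The centre and the simple ideals of $\fh$ are mutually orthogonal for every invariant form. Hence $Q\geq0$ if and only if $W$ has index at least one on each simple ideal. The remaining representations are covered by published tables.
\begin{prop}
A self-dual representation of index less than one of a connected almost simple group has a polynomial algebra of invariants.
\end{prop}
\begin{proof}
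The irreducible representations of index less than one are listed in \cite{AVE}, and the index is additive. Up to trivial summands, the self-dual representations of index less than one are therefore subrepresentations of the following ones, where $U$ is the defining representation.
\begin{itemize}
\item $\mathrm{SL}_n$, $n\geq3$: $(n-1)(U\oplus U^*)$ and $\Lambda^2U\oplus\Lambda^2U^*\oplus U\oplus U^*$. For $n=4$ also $3\Lambda^2U$ and $\Lambda^2U\oplus2(U\oplus U^*)$. For $n=6$ also $\Lambda^3U\oplus2(U\oplus U^*)$.
\item $\mathrm{Sp}_{2n}$, $n\geq1$: $(2n+1)U$ and $\Lambda^2_0U\oplus3U$. For $n=2$ also $2\Lambda^2_0U\oplus U$. For $n=3$ also $\Lambda^3_0U\oplus2U$.
\item $\mathrm{Spin}_m$, $m\geq7$: the self-dual sums of $a$ vector and $b$ (half-)spin representations with $a+2^{\lfloor(m-7)/2\rfloor}b\leq m-3$.
\item $G_2$, $F_4$, $E_6$, $E_7$: respectively $3\C^7$, $2\C^{26}$, $\C^{27}\oplus(\C^{27})^*$ and $2\C^{56}$.
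\end{itemize}
All of these are coregular, that is, have polynomial invariants, by the classification of Schwarz \cite{Sc1} and of Adamovich and Golovina \cite{AG}. Subrepresentations of coregular representations are coregular.
\end{proof}
For anomaly free representations this consequence of the tables is also noted in \cite{DMS}.

\section{Absence of finite dimensional modules}\label{4}
In this section $Z=W$ is a representation. We show that positivity of $\Delta$ bounds the eigenvalues of the Euler operator from both sides in incompatible ways.

\subsection{}\label{4-1}
We borrow the following term from \cite{GW}.
\begin{defi}
A triple $(H,W,S)$ with $S\neq0$ is good if $W$ is self-dual and
\[
|\nu(\beta)|<\Delta(\beta)
\]
for all weights $\nu$ of $S$ and all nonzero $\beta\in\ft_{\mathbb{R}}$.
\end{defi}

\subsection{}\label{4-2}
Let $N=W\oplus W^*$ be the cotangent bundle of $W$, with moment map $\mu:N\rightarrow\fh^*$. Filter $\cD_S$ by total degree in the coordinates $w_i$ and the derivatives $\partial_i$. The Rees algebra is $\mathbb{A}\otimes\End(S)$, where $\mathbb{A}$ is generated over $\C[\hbar]$ by $N^*$ subject to $[x,y]=\hbar^2\{x,y\}$.

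Give the module $M(F)$ from \eqref{MF} the quotient filtration, and let $\cM$ be its Rees module. It has no $\hbar$-torsion. Its reduction
\[
\cF:=\cM/\hbar\cM
\]
is a finitely generated $H$-equivariant $\C[N]$-module with $\cF^H=\gr F$. It is supported on $\mu^{-1}(0)$, because $\widetilde{\xi}$ preserves the filtration.

Let $f\in\C[N]$, lifted to $\mathbb{A}$ by symmetrisation. The operator $\operatorname{ad}f$ is nilpotent on $\mathbb{A}/\hbar^n\mathbb{A}$, so the powers of $f$ form an Ore set there. Put
\begin{equation}\label{Mn}
\cM_n:=(\cM/\hbar^n\cM)[f^{-1}].
\end{equation}
Localisation is exact, so $\cM_n$ is free over $\C[\hbar]/(\hbar^n)$ with reduction $\cF[f^{-1}]$.

\subsection{}\label{4-3}
We will restrict these modules to affine subspaces of $N$.
\begin{lem}
\hfill
\begin{enumerate}
\item[\textup{(a)}] Let $y_1,\ldots,y_d$ be commuting endomorphisms of a free $\C[\hbar]/(\hbar^n)$-module $P$. If their Koszul complex on $P/\hbar P$ has no higher homology, then $P/\sum_iy_iP$ is free.
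\item[\textup{(b)}] Let affine linear functions $y_1,\ldots,y_d$ define a subspace $\Sigma\subseteq N$ of codimension $d$. If $z\in\Sigma$ and $T_z\Sigma+\fh z=N$, then the higher Koszul homology of $y_1,\ldots,y_d$ on $\cF$ vanishes near $z$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) The group $\mathrm{Tor}_1(P/\sum_iy_iP,\C)$ is a quotient of the first Koszul homology of $P/\hbar P$. So $P/\sum_iy_iP$ is flat, hence free.

(b) The Koszul complex computes the derived restriction of $\cF$ to $\Sigma$. By equivariance, its pullback to $H\times\Sigma$ is the derived pullback of $\cF$ along the action map $H\times\Sigma\rightarrow N$. This map is smooth, hence flat, at $(1,z)$.
\end{proof}

\subsection{}\label{4-4}
Let $\C^\times$ act on $N=W\oplus W^*$ with weights $1$ and $-1$. The corresponding grading of $\C[N]$ and of $\cD_S$ is the {\it Euler grading}. For $\epsilon=\pm1$ let $N_\epsilon$ be the common zero set of the homogeneous $H$-invariant polynomials whose Euler degree has sign $\epsilon$. It does not change when $H$ is replaced by $H^0$. Thus $N_\epsilon$ is the unstable locus of $H':=H^0\times\C^\times$ with respect to a character.

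We recall its Kirwan--Ness stratification, see \cite{Ho,MN}. One has $N_\epsilon=\mathcal{S}_1\sqcup\cdots\sqcup\mathcal{S}_q$, with $\bigcup_{j\geq i}\mathcal{S}_j$ closed for all $i$. Each stratum comes with a cocharacter $\gamma=(\beta,m)$ of $T\times\C^\times$ such that $\epsilon m>0$, and the action map is an isomorphism $H'\times^PY\simeq\mathcal{S}_i$. Here $P$ is the parabolic subgroup of nonpositive $\gamma$-weights. The set $Y$ is open in the sum $N_{\leq0}$ of the nonpositive $\gamma$-weight spaces, and contains $\lim_{t\to\infty}\gamma(t)y$ for all $y\in Y$.

Let $C\subseteq N_\epsilon$ be nonempty, closed and $H'$-stable. Take the first stratum $\mathcal{S}_i$ that meets $C$, and let $\fu\subseteq\fh$ be the sum of the positive $\beta$-weight spaces. Then $C\cap Y$ contains a $\gamma$-fixed point $z$, and:
\begin{enumerate}
\item[(i)] the map $\fu\rightarrow N$, $\xi\mapsto\xi z$, is injective;
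\item[(ii)] near $z$, both $C$ and $N_{\leq0}$ lie in the smooth variety $\mathcal{S}_i$, whose tangent space at $z$ is $N_{\leq0}\oplus\fu z$.
\end{enumerate}

\subsection{}\label{4-5}
For trivial $S$ the following also follows from \cite[Thm.~1.1]{MN}.
\begin{prop}
If $(H,W,S)$ is good and $W\neq0$, then $\cA(H,W,S)$ has no nonzero finite dimensional modules.
\end{prop}
\begin{proof}
Let $F$ be such a module. We may assume that it is generated by an eigenvector of
\[
\mathsf{e}:=\sum_i\bigl(w_i\partial_i+\tfrac12\bigr),
\]
with eigenvalue $c$ say. Then $M(F)$ is graded by the eigenvalues of $\mathsf{e}$, so the support $C$ of $\cF$ is $H'$-stable. An element of $\cD(W)^H$ of nonzero Euler degree shifts the generalised eigenspaces of $\mathsf{e}$, and so acts nilpotently on $F$. Hence a power of its symbol kills $\cF$. This shows that $C\subseteq N_1\cap N_{-1}$.

Fix $\epsilon$, and take $\gamma=(\beta,m)$ and $z$ as in \S\ref{4-4}. We will show that $mc$ is a negative real number. This is absurd, since $m$ can be given either sign.

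Take the coordinates $w_i$ dual to a basis of weight vectors, with weights $\chi_i$. Put $a_i:=\chi_i(\beta)+m$. Since $\sum_i\chi_i=0$,
\[
\mathsf{h}:=\sum_ia_i\bigl(w_i\partial_i+\tfrac12\bigr)=m\mathsf{e}-\tau(\beta).
\]
The image of $1\otimes\End(S)$ generates $M(F)$ over $\cD(W)$. On it $\mathsf{h}$ acts as right multiplication by $mc+\sigma(\beta)$. Hence $M(F)$, $\cM$ and $\cF$ are graded by the eigenvalues of $\mathsf{h}$, with $\hbar$ in degree zero. The module $\cF$ is generated in the degrees $mc+\nu(\beta)$, with $\nu$ a weight of $S$.

Let $y_1,\ldots,y_l$ be a homogeneous basis of the linear functions on $N$ of positive degree, with degrees $b_1,\ldots,b_l$. These functions commute in $\mathbb{A}$ and cut out $N_{\leq0}$. By \ref{4-4}(i) we may assume that $y_1,\ldots,y_d$ restrict to a basis of $(\fu z)^*$, where $d=\dim\fu$. Then
\[
\sum_{j\leq d}b_j=\rho_{\fh}(\beta),\qquad\sum_{j\leq l}b_j=\sum_i|a_i|.
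\]
Let $\eta_1,\ldots,\eta_l$ be the linear functions of negative degree with $[\eta_i,y_j]=\hbar^2\delta_{ij}$. In $\mathbb{A}$ we have
\begin{equation}\label{hform}
\hbar^2\mathsf{h}=\sum_{j\leq d}b_j\bigl(y_j\eta_j+\tfrac12\hbar^2\bigr)+\sum_{j>d}b_j\bigl(\eta_jy_j-\tfrac12\hbar^2\bigr).
\end{equation}

Let $\Sigma$ be the zero set of $y_1,\ldots,y_d$. By \ref{4-4}(ii), $\mathcal{S}_i\cap\Sigma$ is smooth at $z$ of dimension $\dim N_{\leq0}$, so it equals $N_{\leq0}$ near $z$. Thus $z$ lies outside the closure of $(C\cap\Sigma)\setminus N_{\leq0}$. By Lemma \ref{4-3}(b), it also lies outside the support of the higher Koszul homology of $y_1,\ldots,y_d$ on $\cF$. These two closed sets are $\gamma$-stable and $z$ is $\gamma$-fixed. So some $\gamma$-invariant polynomial $f$ vanishes on both and has $f(z)\neq0$.

Use this $f$ in \eqref{Mn}. By Lemma \ref{4-3}(a), the graded module
\[
\cM':=\cM_3\Big/\sum_{j\leq d}y_j\cM_3
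\]
is free over $\C[\hbar]/(\hbar^3)$. Its reduction $\cF'$ is a nonzero finitely generated $\C[N][f^{-1}]$-module supported on $N_{\leq0}$. A power of the ideal $(y_1,\ldots,y_l)$ kills $\cF'$, so $\cF'$ has a top degree $\kappa\in mc+\mathbb{Z}$. This is also the top degree of $\cM'$. Some generator of $\cF$ survives in $\cF'$, so $\kappa-mc-\nu(\beta)\in\mathbb{Z}_{\geq0}$ for some weight $\nu$ of $S$.

Choose $u\in\cM_3$ of degree $\kappa$ with nonzero image in $\cF'$. All $y_ju$ vanish in $\cM'$. For $j>d$ so does $\eta_jy_ju$, because $\eta_j$ commutes with $y_1,\ldots,y_d$. For $j\leq d$ the element $y_j\eta_ju$ vanishes in $\cM'$ by definition. Since $\hbar^2u\neq0$ in $\cM'$, formula \eqref{hform} gives
\[
\kappa=\tfrac12\sum_{j\leq d}b_j-\tfrac12\sum_{j>d}b_j=\rho_{\fh}(\beta)-\tfrac12\sum_i|\chi_i(\beta)+m|.
\]

In particular $c$ is real. If $\beta=0$, then $mc\leq-\tfrac12|m|\dim W<0$. If $\beta\neq0$, we use that the weights of $W$ are symmetric and that $|x+m|+|-x+m|\geq2|x|$. This gives $\kappa\leq-\Delta(\beta)$, hence $mc\leq-\Delta(\beta)-\nu(\beta)<0$.
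\end{proof}

\section{Conditions for simplicity}\label{5}
We now show that an ideal of a quantum Hamiltonian reduction gives a finite dimensional module over the reduction of a slice. Together with Sections \ref{3} and \ref{4} this proves the main theorem.

\subsection{}\label{5-1}
Let $p\in\mu^{-1}(0)$ have a closed orbit, with stabiliser $L$. The subspace $\fh p$ is isotropic, and its symplectic orthogonal is $\ker d_p\mu$. Choose an $L$-stable decomposition
\[
N=\fh p\oplus\fq\oplus N_p,
\]
where $\fq$ is isotropic and dual to $\fh p$, and $N_p$ is orthogonal to both. Put $\Sigma:=p+(\fq\oplus N_p)$. By \cite{Lu1}, the map $H\times^L\Sigma\rightarrow N$ is strongly \'etale over a neighbourhood of $p$ in $\Sigma\git L$.
\begin{lem}
Let $Y\subseteq\mu^{-1}(0)\git H$ be a subvariety that is smooth of dimension $k$ at the image of $p$. Suppose that the closed orbits over all nearby points of $Y$ have stabilisers conjugate to $L$. Then, near $p$, the preimage $Y'$ of $Y$ in $\Sigma\git L$ is a smooth $k$-dimensional subvariety of $\Sigma^L$, and $T_pY'\subseteq N_p^L$.
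\end{lem}
\begin{proof}
Strongly \'etale maps preserve closed orbits and stabilisers, and a subgroup of $L$ that is conjugate to $L$ equals $L$. So $Y'\subseteq\Sigma^L\cap\mu^{-1}(0)$ near $p$. Its tangent space lies in $(\fq\oplus N_p)^L\cap\ker d_p\mu=N_p^L$.
\end{proof}

\subsection{}\label{5-2}
Let $(H,W,S)$ be good. Then so is the doubled triple
\[
(\widehat{H},\widehat{W},\widehat{S}):=(H\times H,\,W\oplus W,\,S\otimes S^*).
\]
Transposition of differential operators and of matrices is an anti-isomorphism $\cD_S\rightarrow\cD_{S^*}$. It sends $\widetilde{\xi}$ to $-\widetilde{\xi}$, since $\fh$ acts on $W$ with trace zero. By \S\ref{2-3} we obtain
\[
\cA(H,W,S)\otimes\cA(H,W,S)^{\mathrm{op}}\simeq\cA(\widehat{H},\widehat{W},\widehat{S}).
\]
On symbols, transposition induces the involution $\iota$ of $N$ which is $1$ on $W$ and $-1$ on $W^*$.

\subsection{}\label{5-3}
All quotients of the reduction of a good triple have the same size.
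\begin{prop}
Let $(H,W,S)$ be good. Every nonzero quotient algebra $B$ of $\cA(H,W,S)$ has Gelfand--Kirillov dimension $2(\dim W-\dim H)$.
\end{prop}
\begin{proof}
The algebra $\gr B$ is a finite module over $\C[N]^H$, with support $Y\subseteq\mu^{-1}(0)\git H$. The Gelfand--Kirillov dimension of $B$ is $k:=\dim Y$, see \cite[Prop.~6.6]{KL}.

{\it Step 1: choice of a point.} Take a general point of a $k$-dimensional component of $Y$. Near it $Y$ is smooth, $\gr B$ is Cohen--Macaulay, and the stabilisers of the closed orbits are conjugate. Let $p_1$ lie in the closed orbit over this point, with stabiliser $L_1$. Lemma \ref{5-1} gives $k\leq\dim N_{p_1}^{L_1}$.

By \S\ref{5-2}, the bimodule $B$ is a cyclic $\cA(\widehat{H},\widehat{W},\widehat{S})$-module with generator $1$. Form $\cM$ and $\cF$ for this module as in \S\ref{4-2}. They live on $\widehat{N}=N\oplus N$, and $\cF^{\widehat{H}}=\gr B$ is supported on the graph of $\iota$ over $Y$. Apply \S\ref{5-1} to $\widehat{H}$, to this graph and to the point $p:=(p_1,\iota p_1)$. The stabiliser is $L=L_1\times L_1$, and
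\[
2k\leq\dim\widehat{N}_p^L.
\]

{\it Step 2: choice of coordinates.} We use $p$ as the origin of $\widehat{N}$. This is compatible with the $L$-action and does not change the relations of $\mathbb{A}$. The coisotropic subspace $\Sigma$ is cut out by commuting linear functions $y_1,\ldots,y_d$, which span the $L$-module $(\widehat{\fh}/\fl)^*$. Put
\[
\cG:=\bigl(\cF/(y_1,\ldots,y_d)\cF\bigr)^L.
\]
Near $p$ this is the pullback of $\gr B$ along the \'etale map $\Sigma\git L\rightarrow\widehat{N}\git\widehat{H}$. So it is Cohen--Macaulay there, with smooth support $Y'$ of dimension $k$, and $T_pY'\subseteq\widehat{N}_p^L$.

Some Lagrangian subspace of $\widehat{N}_p^L$ meets $T_pY'$ trivially. Indeed, the $k$-planes that meet every Lagrangian nontrivially form a closed set, stable under the symplectic group. If it were nonempty, it would contain a plane fixed by a Borel subgroup. Such a plane is isotropic, and so does meet some Lagrangian trivially.

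Hence there are commuting linear functions $y_{d+1},\ldots,y_{d+k}$ on $\widehat{N}_p^L$ that restrict to a basis of $(T_pY')^*$. We regard them as $L$-invariant functions on $\widehat{N}$. They commute with $y_1,\ldots,y_d$. At $p$ they form a system of parameters for $\cG$, hence a regular sequence.

Split $\widehat{N}_p=\C^{2k}\oplus N'$ as a symplectic $L$-module, in such a way that $y_{d+1},\ldots,y_{d+k}$ and their conjugate variables are coordinates on the trivial summand $\C^{2k}$. Since $\widehat{W}$ and $\widehat{\fh}/\fl$ are self-dual, we have $N'\simeq W'\oplus W'$ for a self-dual $L$-module $W'$ with
\begin{equation}\label{Wprime}
\widehat{W}\simeq W'\oplus\widehat{\fh}/\fl\oplus\C^k.
\end{equation}
A symplectic representation is determined by its underlying representation, so $N'\simeq T^*W'$. By \eqref{Wprime}, the triple $(L,W',\widehat{S})$ is good.

{\it Step 3: a finite dimensional module.} Choose an $L$-invariant polynomial $f$ with $f(p)\neq0$ and with two further properties. It vanishes on the support of the higher Koszul homology of $y_1,\ldots,y_d$ on $\cF$, and it vanishes at all points other than $p$ of the support of $\cG/(y_{d+1},\ldots,y_{d+k})\cG$. This is possible by Lemma \ref{4-3}(b) and Step 2, because $p$ is fixed by $L$. With $\cM_n$ as in \eqref{Mn}, set
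\[
P_n:=\Bigl(\cM_n\Big/\sum_{i\leq d}y_i\cM_n\Bigr)^L,\qquad F_n:=P_n\Big/\sum_{i>d}y_iP_n.
\]
By Lemma \ref{4-3}(a) and the reductivity of $L$, the module $P_n$ is free over $\C[\hbar]/(\hbar^n)$ with reduction $\cG[f^{-1}]$. By the same lemma $F_n$ is free, and its reduction is nonzero and finite dimensional. Hence $F_\infty:=\varprojlim F_n$ is a free $\C[[\hbar]]$-module of finite positive rank.

Let $\mathbb{A}'\subseteq\mathbb{A}$ be the subalgebra generated over $\C[\hbar]$ by the linear functions on $N'$. It commutes with all $y_i$, so $(\mathbb{A}'\otimes\End(\widehat{S}))^L$ acts on $F_\infty$.

For $\xi\in\fl$, the element $\hbar^2\tau(\xi)\in\mathbb{A}$ is the symmetrised quadratic Hamiltonian of $\xi$. It is not affected by the change of origin, since $\xi p=0$. So it is the sum of the symmetrised Hamiltonian $\mu'(\xi)\in\mathbb{A}'$ and of a contribution from $\widehat{\fh}p\oplus\fq$. The latter lies in $\sum_{i\leq d}y_i\mathbb{A}$, because the ordering constant is a multiple of $\Tr_{\widehat{\fh}/\fl}(\xi)=0$. As $\hbar^2\widetilde{\xi}$ kills $\cM_n^L$, the element $\mu'(\xi)+\hbar^2\sigma(\xi)$ kills $P_n$.

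It follows that $F_\infty[\hbar^{-1}]$ is a nonzero finite dimensional module over
\[
\C((\hbar))\otimes\cA(L,W',\widehat{S}).
\]
The algebra $\cA(L,W',\widehat{S})$ is finitely generated, so by the Nullstellensatz it has a nonzero finite dimensional complex representation.

{\it Step 4: conclusion.} Proposition \ref{4-5} forces $W'=0$. Since $(L,0,\widehat{S})$ is good, $L$ has no nonzero cocharacters and is finite. Now \eqref{Wprime} gives $k=\dim\widehat{W}-\dim\widehat{H}$.
\end{proof}

\subsection{}\label{5-4}
We draw the consequence for the algebra of operators on covariants.
\begin{cor}
If $(H,W,S)$ is good, then $A=A(H,W,S)$ is simple over $\C[W]^H$.
\end{cor}
\begin{proof}
Let $f\in\C[W]^H$ be nonzero. The module of covariants is torsion free, and differential operators extend uniquely to its localisation at $f$. So $f$ is not a zero divisor in $A$. Factoring out an ideal that contains such an element lowers the Gelfand--Kirillov dimension by at least one \cite[Prop.~3.15]{KL}. By Proposition \ref{5-3}, this is only possible if $A/AfA=0$.
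\end{proof}

\subsection{}\label{5-5}
It remains to show that every self-dual quotient can be reached from a good one.
\begin{proof}[Proof of Theorem \ref{1-4}]
We use induction on $\dim H$. By Lemma \ref{2-2} we may assume that $H$ is connected.

Let $L$ be the stabiliser of a point in the closed orbit over a general point of $W\git H$. The theorem of Luna and Richardson \cite{LR} gives
\[
W\git H\simeq W^L\git\bigl(N_H(L)/L\bigr).
\]
The $N_H(L)$-module $W^L$ is self-dual, since $(W^L)^*\simeq(W^*)^L$. If $\dim L>0$, then the induction hypothesis applies. So we may assume that some point of $W$ has a finite stabiliser.

Suppose next that $W$ has index less than one for some connected almost simple normal subgroup $H_1\subseteq H$. Then $\C[W]^{H_1}$ is a polynomial algebra by Proposition \ref{3-8}. Let $\mathfrak{m}$ be its augmentation ideal and $W':=(\mathfrak{m}/\mathfrak{m}^2)^*$. A graded $H$-stable complement of $\mathfrak{m}^2$ in $\mathfrak{m}$ yields an $H$-equivariant isomorphism $W\git H_1\simeq W'$. Hence
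\[
W\git H\simeq W'\git(H/H_1).
\]
To see that $W'$ is self-dual, let $\theta$ be a Chevalley involution of $H$. It preserves $H_1$, and twisting by $\theta$ turns each representation into its dual. As $W$ is isomorphic to its twist, so is $W'$. The induction hypothesis applies again.

In the remaining case $Q\geq0$ by \S\ref{3-8}. Proposition \ref{3-7} shows that $(H,W,\C)$ is good. By Corollary \ref{5-4} and \S\ref{2-1}, the algebra $\cD(W\git H)$ is simple.
\end{proof}

\section{Quantum observables on graph connections}\label{6}
We apply the preceding results to the setting of \S\ref{1-1}. Replacing the groups $K_v$ by their closures does not change the invariant functions, so we assume that they are closed. Put $Z:=G_{\C}^E$ and $H:=\mathbf{K}_{\C}$. Then $\C[Z]=\mathcal{R}(G^E)$ and $X_{\Gamma,G,\mathbf{K}}=Z\git H$. We write $\fg$ for the Lie algebra of $G_{\C}$.

\subsection{}\label{6-1}
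We begin with the intrinsic algebra.
\begin{proof}[Proof of Corollary \ref{1-5}]
A nondegenerate invariant symmetric form on $\fg$ defines a bi-invariant nondegenerate form on the tangent bundle of $Z$. So $T_zZ$ is a self-dual $H_z$-module for every $z$. By \S\ref{2-4} all slice representations are self-dual. Now combine Theorem \ref{1-4} with Proposition \ref{2-5}.
\end{proof}

\subsection{}\label{6-2}
From now on we are in the situation of Theorem \ref{1-6}. Put $R:=\C[Z]^H$.
\begin{lem}
We have $A_{\Gamma,G,S}=A(H,Z,S)$. Each nonzero ideal of this algebra contains a nonzero element of $R$.
\end{lem}
\begin{proof}
Since $H$ is connected and $S$ is irreducible, $\sigma(\fh)$ generates $\End(S)$. Modulo $\cD_S\widetilde{\fh}$, a factor $\sigma(\xi)$ on the right can be replaced by $-\tau(\xi)$. Hence $\cD_S=\cD(Z)+\cD_S\widetilde{\fh}$, and taking invariants gives the first statement.

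Let $A_0$ be the subalgebra of $R$-linear operators in $A(H,Z,S)$, and $\mathbb{K}$ the fraction field of $R$. The algebra $A_0$ contains the operators $\langle\psi,\cdot\rangle\phi$, for $\phi\in\cH$ and $\psi$ a covariant with values in $S^*$. For $\phi\neq0$ there is a $\psi$ with $\langle\psi,\phi\rangle\neq0$, namely the Hermitian dual of $\phi$ on the compact group $G^E$. Therefore
\[
\mathbb{K}\otimes_RA_0=\End_{\mathbb{K}}(\mathbb{K}\otimes_R\cH).
\]
This algebra is simple, so each nonzero ideal of $A_0$ meets $R\setminus\{0\}$. Repeated commutators with functions show that each nonzero ideal of $A(H,Z,S)$ meets $A_0\setminus\{0\}$.
\end{proof}

\subsection{}\label{6-3}
Choose a spanning tree of $\Gamma$. Gauging the connection to $1$ on its edges identifies $Z$ with $H\times^{G_{\C}}G_{\C}^r$, where $G_{\C}$ is embedded diagonally in $H$ and acts on $G_{\C}^r$ by conjugation. Let $z\in G_{\C}^r$ have a closed orbit. Its stabiliser $L$ is the common centraliser of its entries, and
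\begin{equation}\label{graphslice}
W_z\simeq\fg^{\oplus(r-1)}\oplus\fl,\qquad\Delta=(r-1)\rho_{\fg}.
\end{equation}
The orbit of $z$ is closed when its entries generate a subgroup with reductive Zariski closure \cite{Ri}.

A connected compact Lie group is topologically generated by two elements. As $r\geq2$, the centraliser in $G_{\C}$ of any closed connected subgroup of $G$ therefore occurs as $L$. In particular the centre of $G$ occurs. It acts trivially on $S$, so $\cH\neq0$.

\subsection{}\label{6-4}
We can now determine the threshold.
\begin{proof}[Proof of Theorem \ref{1-6}]
By Lemma \ref{6-2} and Proposition \ref{2-5}, $A_{\Gamma,G,S}$ is simple if and only if $A(L,W_z,S)$ is simple over $\C[W_z]^L$ for all closed orbits. In terms of the fundamental coweights $\varpi_i^\vee$, the condition of the theorem reads
\begin{equation}\label{threshold}
\lambda(\varpi_i^\vee)<2(r-1)\varrho(\varpi_i^\vee)\qquad\text{for all }i.
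\end{equation}

Suppose that \eqref{threshold} holds. A nonzero real cocharacter of $L$ is conjugate in $G_{\C}$ to a dominant one, say $\beta$. For each weight $\nu$ of the diagonal action on $S$ we have
\[
\nu(\beta)\leq\lambda(\beta)<2(r-1)\varrho(\beta)=(r-1)\rho_{\fg}(\beta).
\]
Applying this also to the negative of the cocharacter, we see from \eqref{graphslice} that $(L,W_z,S)$ is good. Corollary \ref{5-4} then gives simplicity.

Suppose that \eqref{threshold} fails for the index $i$. By \S\ref{6-3} we may choose $z$ such that $L$ is the centre of the Levi subgroup $Z_{G_{\C}}(\varpi_i^\vee)$. The root $\alpha_i$ maps $L$ onto $\C^\times$, with kernel the centre of $G$. So $L$ acts on $W_z$ and on $S$ through $\C^\times$, and $\lambda(\varpi_i^\vee)$ is a weight of $S$.

By \eqref{graphslice}, the algebra $\C[W_z]$ has linear generators $x_1,\ldots,x_q$ of weights $-a_1,\ldots,-a_q$, generators $x_1',\ldots,x_q'$ of weights $a_1,\ldots,a_q$, and further generators $w$ of weight zero. The $a_j$ are positive integers, one of them equals $1$, and
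\[
\sum_ja_j=2(r-1)\varrho(\varpi_i^\vee)\leq\lambda(\varpi_i^\vee).
\]
Let $f:=\prod_jx_jx_j'$, which is invariant. Consider the following $\cD(W_z)$-subquotient of $\C[W_z][f^{-1}]$:
\[
\mathcal{P}:=\C[w,x]\otimes\bigotimes_{j=1}^q\bigl(\C[x_j',(x_j')^{-1}]/\C[x_j']\bigr).
\]
Its weights are all the integers not exceeding $-\sum_ja_j$, and each weight space is finitely generated over $\C[w]$. Hence $(\mathcal{P}\otimes S)^L$ is nonzero, and it is killed by a power $f^n$.

An operator that kills the covariants also kills their localisation at $f$. So $(\mathcal{P}\otimes S)^L$ is a module over $A(L,W_z,S)$, and its annihilator is a proper ideal containing $f^n$. Thus $A(L,W_z,S)$ is not simple over $\C[W_z]^L$, and $A_{\Gamma,G,S}$ is not simple.
\end{proof}

\end{document}
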